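\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\defl}{def}
\DeclareMathOperator{\ver}{ver}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ord}{ord}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
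\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\N}{\mathrm{N}}

\begin{document}

\title[Zeta elements over non-abelian extensions]{Zeta elements for $\GG_m$ over non-abelian extensions and Chinburg's third conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Burns, Kurihara and Sano deduce the equivariant Tamagawa number conjecture for $\GG_m$ over abelian extensions from three hypotheses of commutative Iwasawa theory. We show that these hypotheses, taken over all base fields, imply the conjecture for every Galois extension and at every prime, including $2$, up to roots of unity. We then determine the resulting signs on self-dual characters. It follows that the hypotheses imply the exact conjecture over $\ZZ$ for symmetric groups and for all totally real or CM fields. Under a local condition at $2$ that holds for all tame extensions, they also imply Chinburg's $\Omega(3)$-conjecture.
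\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The main theorem of Burns, Kurihara and Sano \cite[Theorems 1.1 and 5.2]{BKS} is a criterion for the equivariant Tamagawa number conjecture (eTNC) for the untwisted Tate motive. It concerns an abelian extension $K_\infty/k$ that is finite over a $\ZZ_p$-extension of a number field $k$. The $p$-component of the eTNC for its finite layers is deduced from a higher rank main conjecture (hIMC), a finiteness condition (F) of Gross--Kuz'min type, and congruences (MRS) between Rubin--Stark elements.

Burns and Sano \cite{BS} have extended this criterion to arbitrary Galois extensions by using non-commutative versions of the hypotheses. In this article we show that the commutative hypotheses already control the non-abelian case almost completely.

\subsection{From abelian extensions to Galois extensions}

Let $L/k$ be a finite Galois extension of number fields with group $G$, and let $R(G)$ be the ring of virtual characters of $G$. The eTNC asserts that a class $T\Omega(L/k)\in K_0(\ZZ[G],\RR[G])$ vanishes. Its $p$-component $T\Omega_p(L/k)$ is represented by a homomorphism $R(G)\to\CC_p^\times$, the quotient of the leading terms of Artin $L$-functions at zero by equivariant regulators. We consider the following hypothesis.
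\begin{itemize}
\item[(Ab$_p$)] $T\Omega_p$ vanishes for every finite abelian extension of number fields.
\end{itemize}
This holds if every such extension lies in a tower that satisfies the hypotheses of \cite[Theorem 5.2]{BKS}. For other approaches to it see \cite{BBDS,BB}. We also use a local condition on $L/k$.
\begin{itemize}
\item[($*$)] If $v$ is a $2$-adic place of $k$ and $[k_v:\QQ_2]$ is odd, then the completions of $L$ above $v$ do not contain $\sqrt{-1}$.
\end{itemize}
This holds, for example, if $L/k$ is at most tamely ramified above $2$.

\begin{theorem}\label{main}
Let $p$ be any prime and assume {\rm (Ab$_p$)}. Then, for every finite Galois extension $L/k$ with group $G$, the class $T\Omega_p(L/k)$ is represented by a $\Gal(\overline\QQ/\QQ)$-equivariant homomorphism $w:R(G)\to\mu_p$ with the following properties.
\begin{itemize}
\item[(i)] $w(\rho)$ depends only on the restriction of $\rho$ to a Sylow $p$-subgroup.
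\item[(ii)] $w(\rho)=1$ if $\rho$ is orthogonal.
\item[(iii)] $w(\rho)=1$ if $\rho$ is symplectic, provided that $p$ is odd or $(*)$ holds.
\end{itemize}
Moreover, $T\Omega_p(L/k)=0$ if $L$ is totally real or CM.
\end{theorem}

Chinburg \cite{Ch} has conjectured that the class $\Omega(L/k,3)\in K_0(\ZZ[G])$ of a Tate sequence equals the class $W_{L/k}$ defined by symplectic root numbers. Since $2W_{L/k}=0$, the case $p=2$ and the sign in (iii) are essential for the next result.

\begin{corollary}\label{cor}
Assume the eTNC for all abelian extensions of number fields. Let $L/k$ be a finite Galois extension with group $G$.
\begin{itemize}
\item[(i)] If $(*)$ holds, or if $G$ has no irreducible symplectic character, then $\Omega(L/k,3)=W_{L/k}$. In all cases $2\,\Omega(L/k,3)=0$.
\item[(ii)] The eTNC holds for $L/k$ in each of the following cases:
\begin{itemize}
\item[(a)] all characters of $G$ are orthogonal, as for symmetric groups and all finite Coxeter groups;
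\item[(b)] all characters of $G$ are real-valued and $(*)$ holds;
\item[(c)] $L$ is totally real or CM.
\end{itemize}
\item[(iii)] $T\Omega(L/k)$ is killed by the product of the primes that divide $\#G$.
\end{itemize}
\end{corollary}

When the Sylow $p$-subgroups of $G$ are abelian, the reduction of the $p$-component to abelian extensions follows from the induction theorem of Gruenberg, Ritter and Weiss \cite{GRW}. For other groups, further congruences between different abelian subquotients are needed, and Theorem \ref{main} supplies them up to the factor $w$.

\subsection{The case of CM-fields}

The proof needs one non-abelian input, which we establish unconditionally. It extends \cite[Corollary 1.2]{BKS}.

\begin{theorem}\label{cm}
Let $L/k$ be a finite Galois CM-extension of a totally real field, with group $G$ and complex conjugation $c$. For every prime $p$, the class $T\Omega_p(L/k)$ vanishes after extension of scalars to $\ZZ_p[G]/(1+c)$.
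\end{theorem}

For abelian $G$ this is due to Bullach, Burns, Daoud and Seo \cite{BBDS} for odd $p$, and to Dasgupta, Kakde and Silliman \cite{DKS} for all $p$. We use the latter result. For odd $p$ it is known to extend to groups with abelian Sylow $p$-subgroups (see \cite[\S1.2]{DKS}). Burns \cite{Bu} treats general $G$ and odd $p$ under hypotheses on $\mu$-invariants and on orders of vanishing of $p$-adic $L$-functions.

\subsection{Methods and remaining questions}

Sections \ref{cong} and \ref{cmsec} follow the strategy, originating with Burns and Kato, by which Ritter and Weiss \cite{RW1,RW2} and Kakde \cite{Ka} proved the non-commutative main conjecture for odd $p$ when $\mu=0$. Our congruences are a Burnside ring form of their M\"obius--Wall congruences, and the induction on a central commutator comes from Oliver \cite{Ol}. We avoid $\mu$-invariants by using auxiliary primes, in the manner of Kolyvagin, of Wiles \cite{Wi} and of Taylor and Wiles (compare also \cite{BBDS,DKS}).

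In \S\ref{lg} we show that, up to roots of unity, the obstruction to passing from abelian to Galois extensions is local, and can therefore be computed in totally real fields. The auxiliary extensions used there are modelled on those of Scholz, Reichardt and Neukirch. In \S\ref{signs} we determine the signs at $p=2$ by showing that they define a Steinberg symbol.

One would like (Ab$_p$) to imply $T\Omega_p(L/k)=0$ for all $L/k$. We do not prove this: we cannot determine $w$ on general characters that are not self-dual, and we cannot remove $(*)$. Note also that, unlike \cite{BKS}, we need the abelian hypothesis over auxiliary base fields and not just in one tower.

\begin{notation}
We fix $p$ and an isomorphism $\CC\simeq\CC_p$. For a number field $F\subset\overline\QQ$ we write $G_F$ for its absolute Galois group. For each place $\ell$ of $\QQ$ we fix a decomposition group $G_\ell\subset G_\QQ$. The character of $\QQ(\sqrt{-1})/\QQ$ is denoted by $\omega$, for every $p$. The letter $O$ denotes the valuation ring of a finite unramified extension of $\QQ_p$, and $\varphi$ is its Frobenius automorphism. For a square matrix $A$ over a group ring and a character $\rho$, we put $\Det(A)(\rho):=\det\rho(A)$. We write $\ver$ for the transfer.
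\end{notation}

\section{The eTNC for the untwisted Tate motive}

\subsection{Relative $K$-groups}

For a finite group $G$ put
\[ \cK(G):=\Hom(R(G),\CC_p^\times)/\Det(\ZZ_p[G]^\times)\simeq K_0(\ZZ_p[G],\CC_p[G]). \]
We write this group additively. Induction, restriction and inflation of characters induce maps $\res$, $\ind$ and $\defl$ respectively.

Let $\cK^0(G)$ consist of the classes with zero image in every abelian subquotient of $G$. These subgroups are stable under the three maps, by Mackey's formula. By Brauer induction, every representative of a class in $\cK^0(G)$ is unit-valued and $\Gal(\overline\QQ_p/\QQ_p)$-equivariant. We use the following known facts.

\begin{itemize}
\item[(K1)] A class in $\cK^0(G)$ vanishes if its restriction to every $p$-elementary subgroup vanishes \cite[Proposition 9]{GRW}. Such a subgroup has the form $C\times P$, with $P$ a $p$-group and $C$ cyclic of order prime to $p$. The class of $u$ in $\cK^0(C\times P)$ vanishes if and only if, for each character $\chi$ of $C$, the function $u_\chi:\rho\mapsto u(\chi\rho)$ lies in $\Det(\ZZ_p[\chi][P]^\times)$.
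\item[(K2)] For a $p$-group $P$, the torsion subgroup of $\Det(O[P]^\times)$ is $\Det(\mu(O)\times P)$ (Higman, Wall; see \cite[Theorem 7.3]{Ol}).
\item[(K3)] Suppose that $e:G\to\{0,1\}$ is such that $e(g)$ depends only on the conjugacy class of the subgroup generated by the $p$-regular part of $g$. Then $e$ is a $\ZZ_{(p)}$-linear combination of characters $\Ind_H^G1$. For the indicator function $e_G$ of the elements of $p$-power order, only $p$-subgroups $H$ are needed. This follows from Dress's description of the idempotents of the $p$-local Burnside ring \cite{Dr}.
\end{itemize}
Multiplication of characters by $\Ind_H^G1$ induces $\ind\circ\res$. So the functions in (K3) act on the $p$-power torsion of $\cK^0(G)$.

\subsection{The classes $T\Omega$}

A \emph{family} is a collection of classes $\cT_{L/k}\in\cK(\Gal(L/k))$, indexed by all finite Galois extensions of number fields, that is compatible with $\res$ and $\defl$. The classes $T\Omega_p(L/k)$ form a family, and $T\Omega(L/k)$ maps to $\Omega(L/k,3)-W_{L/k}$ in $K_0(\ZZ[G])$; see \cite[\S4]{BrBu}. Conventions differ by a sign and by the duality involution, neither of which affects our statements.

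Let $S$ be a finite set of places of $k$ containing the archimedean, $p$-adic and ramified places. Let $T$ consist of two places outside $S$ of different residue characteristics. The complex $C_{L,S,T}$ of \cite[\S2.2]{BKS} is defined for any $G$, and is represented by a square matrix $A$ over $\ZZ_p[G]$ with cokernel $H^1(C_{L,S,T})$.

Together with the Dirichlet regulator, $A$ defines an invertible matrix over $\CC_p[G]$. The class $T\Omega_p(L/k)$ is represented by the quotient $u$ of $\rho\mapsto L^*_{S,T}(\rho^\vee,0)$ by the determinant of this matrix (cf.\ \cite[\S10]{BS}). In particular,
\begin{equation}\label{value}
u(\rho)\Det(A)(\rho)=L_{S,T}(\rho^\vee,0)
\end{equation}
for every character $\rho$, since both sides vanish whenever the regulator intervenes.

Twisting by $\omega$ preserves $\Det(\ZZ_p[G]^\times)$ when $\sqrt{-1}\in L$. We therefore obtain a second family $T\Omega^\omega$, in which $T\Omega^\omega_{L/k}$ is the class of $\rho\mapsto u(\omega\rho)$ for a representative $u$ of $T\Omega_p(L(\sqrt{-1})/k)$.

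\section{Congruences for determinants}\label{cong}

\subsection{A ring of congruences}

Let $\G$ be a pro-$p$ group and $Z$ an open central subgroup. In this subsection all subgroups contain $Z$. Put $\Lambda_U:=O[[U^\ab]]$, and let $J_U$ be the image of the trace $\tr$ of $N_\G(U)/U$ on $\Lambda_U$. If $U\subset H$ has index $p^n$, let $\ver:\Lambda_H\to\Lambda_U$ be the continuous ring homomorphism given by the transfer on $H^\ab$ and by $\varphi^n$ on $O$.

Let $\fA(\G,Z)$ be the ring of $\G$-invariant elements of $\prod_U\Lambda_U$. For $y\in\Lambda_H$ define $\langle H,y\rangle\in\fA(\G,Z)$ by
\[ \langle H,y\rangle_U:=\sum_{g\in\G/H,\ U\subset gHg^{-1}}\ver(gyg^{-1}). \]
Let $\fB(\G,Z)$ be the sum of the compact $\ZZ_p$-modules $\langle H,\Lambda_H\rangle$. We omit $Z$ when it is trivial. Forgetting components maps $\fB(\G,Z)$ into $\fB(\G,Z')$ for central $Z'\supset Z$. For closed $N\subset Z$, projection maps $\fB(\G,Z)$ onto $\fB(\G/N,Z/N)$.

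\begin{lemma}\label{ring}\
\begin{itemize}
\item[(i)] Let $\cX$ be a finite $\G/Z$-set, and let $b(x)\in\fB(\G_x,Z)$ be given equivariantly for $x\in\cX$. Then $(\sum_{x\in\cX^U}b(x)_U)_U\in\fB(\G,Z)$.
\item[(ii)] $\fB(\G,Z)$ is a ring. It contains $(a^{\#(U\backslash\cY)})_U$ for every $a\in\ZZ_p$ and every finite $\G/Z$-set $\cY$.
\item[(iii)] If $b\in\fB(\G,Z)$ and $b_V=0$ for all $V\supsetneq U$, then $b_U\in J_U$.
\end{itemize}
\end{lemma}

\begin{proof}
For $\cX=\G/H$, the construction in (i) sends $\langle H',y\rangle$, formed in $H$, to $\langle H',y\rangle$, formed in $\G$. This proves (i).

Applying (i) to $\G/H\times\G/H'$ gives closure under products. Applying it to the set of maps $\cY\to\{1,\dots,a\}$ gives the rest of (ii) for positive integers $a$, and hence for all $a$ by continuity.

For (iii), write $b=\sum\langle H,y_H\rangle$ with one $H$ from each conjugacy class. Suppose that some $H$ with $\langle H,y_H\rangle\ne0$ strictly contains a conjugate of $U$, and take one of least index. Then $\tr(y_H)=b_H=0$. As $\Lambda_H$ is an inverse limit of permutation modules, $\hat H^{-1}(N_\G(H)/H,\Lambda_H)=0$. So $y_H$ is a sum of elements $gyg^{-1}-y$ with $g\in N_\G(H)$, and $\langle H,y_H\rangle=0$. This contradiction shows that only the class of $U$ contributes to $b_U$.
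\end{proof}

\subsection{A characterization of determinants}

Let $P$ be a finite $p$-group. For a function $u$ on its characters, define $u_U\in\CC_p[U^\ab]$ by $\psi(u_U)=u(\Ind_U^P\psi)$ for all linear characters $\psi$ of $U$.

\begin{lemma}\label{det}
For every $m\times m$ matrix $A$ over $O[P]$ one has $(\Det(A)_U)_U\in\fB(P)$.
\end{lemma}

\begin{proof}
By continuity we may assume that $A=\sum_{i\in I}\zeta_ig_iE_{j_il_i}$. Here $I$ is finite, $g_i\in P$, the $\zeta_i$ are roots of unity of order prime to $p$, and the $E_{jl}$ are matrix units. Put $\cY:=P\times\{1,\dots,m\}$. Let $\cX$ be the $P$-set of maps $f:\cY\to I$ such that $j_{f(g,j)}=j$ for all $(g,j)$ and such that
\[ \pi_f(g,j):=(gg_{f(g,j)},\,l_{f(g,j)}) \]
is a permutation of $\cY$.

If $f$ has stabilizer $H$, then $\pi_f$ is an automorphism of the free $H$-set $\cY$, so it is given by a monomial matrix over $H$. Let $y_f\in\Lambda_H$ be the product of the non-zero entries of this matrix and of the $\zeta_{f(x)}$ for $x\in H\backslash\cY$.

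The element $\Det(A)_U$ is the determinant of $A$ on $\Lambda_U\otimes_{O[U]}O[P]^m$. The Leibniz formula and the definition of the transfer give
\[ \Det(A)_U=\sum_{f\in\cX^U}(-1)^{\#(U\backslash\cY)}(-1)^{\#(U\backslash\cY/\pi_f)}\ver(y_f). \]
Now apply Lemma \ref{ring}(i) and (ii).
\end{proof}

\begin{theorem}\label{criterion}
Let $u:R(P)\to\CC_p^\times$ be a homomorphism such that $u_U\in\Lambda_U^\times$ for all $U$ and $(u_U)_U\in\fB(P)$. Then $u\in\Det(O[P]^\times)$.
\end{theorem}

\begin{proof}
We use induction on $\#P$, the abelian case being clear. If $P$ is not abelian, it has a central commutator $z=[a,b]$ of order $p$: take for $a$ a suitable power of a non-central element of the second centre. By induction and Lemma \ref{det}, we may assume that $u$ is trivial on $R(P/\langle z\rangle)$. We claim that
\begin{equation}\label{trace}
u_U-1\in(1-z)J_U\quad\text{for all }U\ni z.
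\end{equation}

Consider any $x\in\fB(P,\langle z\rangle)$ with $x_U\in(1-z)\Lambda_U$ for all $U$, and take $U$ maximal with $x_U\neq0$. Then $x_U\in J_U$ by Lemma \ref{ring}(iii). The module $J_U$ has an $O$-basis permuted by $z$, so $\hat H^{-1}(\langle z\rangle,J_U)=0$ and $x_U=(1-z)\tr(y)$ for some $y$. The transfer of $z$ to any proper subgroup of $U$ containing $z$ is trivial. So subtracting $\langle U,(1-z)y\rangle$ from $x$ kills the components at the conjugates of $U$ and changes no others. Repeating this proves \eqref{trace}.

Write $\log u(\rho)=\rho(\lambda)$, where $\lambda=\sum a_g[g]$ is a linear combination of conjugacy classes. Fix $g$ and put $U:=\langle g,z\rangle$, which is abelian. The elements $(1-z)^n/n$ lie in $(1-z)\ZZ_p[z]$ and tend to zero, so \eqref{trace} gives $\log u_U\in J_U$. The coefficient of $g$ in any element of $J_U$ is divisible by $[C_P(g):U]$. By the formula for induced characters, its coefficient in $\log u_U$ is $[C_P(g):U]a_g$. Hence $a_g\in O$.

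Since $\lambda$ has zero image for $P/\langle z\rangle$, it is the image of $(1-z)y$ for some $y\in O[P]$. Since $a$ is conjugate to $az$, we may subtract a multiple of $a$ from $y$ and assume that $y$ has augmentation zero. Then $y$ is topologically nilpotent, and successive approximation in the commutative ring $O[z,y]$ gives $v\in1+(1-z)yO[z,y]$ with $\log v=(1-z)y$.

After dividing by $\Det(v)$, we may assume that $u$ has finite order, and \eqref{trace} still holds. By (K2), $u_U$ is a power of $z$ for each $U\ni z$. Thus $u_P=1$. If $U\ne P$, then $N_P(U)\ne U$, so \eqref{trace} shows that the coefficient of the identity in $u_U-1$ is divisible by $p$. Hence $u_U=1$. Every irreducible character of $P$ is induced from a linear character of a subgroup containing $z$, so $u=1$.
\end{proof}

\subsection{Cancellation}

Suppose that $\alpha:\G\to\ZZ_p$ is surjective with finite kernel and that $Z\simeq\ZZ_p$. We also write $\alpha$ for the induced maps $\Lambda_U\to O[[\ZZ_p]]$.

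\begin{lemma}\label{cancel}
Let $b\in\fB(\G,Z)$ satisfy $\alpha(b_\G)\not\equiv0\pmod p$. If $x\in\fA(\G,Z)$ and $bx\in\fB(\G,Z)$, then $x\in\fB(\G,Z)$.
\end{lemma}

\begin{proof}
One has $\alpha(\langle H,y\rangle_U)\equiv\#(\G/H)^U\cdot\alpha(y)^{[\G:U]/[\G:H]}\pmod p$ whenever $(\G/H)^U$ is non-empty, and $p$ divides $\#(\G/H)^U$ for $H\ne\G$. So $\alpha(b_U)\equiv\alpha(b_\G)^{[\G:U]}\not\equiv0\pmod p$.

The $O[[Z]]$-module $\Lambda_U$ has a basis permuted by $N_\G(U)/U$, namely the inverse image in $U^\ab$ of a set of representatives of $\alpha(U)/\alpha(Z)$. Hence $\hat H^0(N_\G(U)/U,\Lambda_U)$ is a direct sum of modules $O[[Z]]/p^i$. Modulo any given power of $p$, some power of $b_U$ is congruent to an element of $O[[Z]]\setminus pO[[Z]]$. So $b_U$ acts injectively on this cohomology group.

Suppose that $x_V=0$ for all $V$ of smaller index than $U$. Then $b_Ux_U\in J_U$ by Lemma \ref{ring}(iii), and so $x_U=\tr(y)$ for some $y$. We replace $x$ by $x-\langle U,y\rangle$ and continue until $x=0$.
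\end{proof}

\section{The case of CM-fields}\label{cmsec}

In this section we prove the following unconditional result.

\begin{theorem}\label{real}
If $M$ is totally real, then $T\Omega^\omega_{M/k}=0$.
\end{theorem}

This implies Theorem \ref{cm}. Indeed, we may assume there that $\sqrt{-1}\in L$, and then $g\mapsto\omega(g)\bar g$ induces an isomorphism $\ZZ_p[G]/(1+c)\simeq\ZZ_p[G/\langle c\rangle]$.

We fix a totally real field $k$ of degree $d$ and a totally even character $\chi_0$ of $G_k$ of order prime to $p$. We put $\chi:=\omega\chi_0$ and $O:=\ZZ_p[\chi_0]$. The set $S$ always contains the places above $2p\infty$ and those at which $\chi$ ramifies.

\subsection{Eisenstein congruences}

Let $M/k$ be a totally real finite Galois $p$-extension with group $\G$, unramified outside $S$. Let $t>1$ be an integer prime to $S$ and to the discriminant of $k$. For $U\subset\G$ put $F:=M^U$ and $d_F:=[F:\QQ]$. For odd $\kappa\geq1$ define $\Theta_{\kappa,U}\in\Lambda_U[1/p]$ by
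\[ \psi(\Theta_{\kappa,U})=\bigl(1-t^{\kappa d_F}\vartheta(t\cO_F)\bigr)\,2^{-d_F}L_{F,S}(\vartheta,1-\kappa),\qquad\vartheta:=(\chi\psi)^{-1}. \]

\begin{proposition}\label{eis}
The tuple $\Theta_1:=(\Theta_{1,U})_U$ belongs to $\fB(\G)$.
\end{proposition}

\begin{proof}
We adapt \cite{RW1}. By continuity of $p$-adic $L$-functions, $\Theta_1$ is the limit of the $\Theta_\kappa$ for $\kappa=1+2(p-1)p^j$. So it is enough to treat odd $\kappa\ge3$.

Restrict the Hilbert Eisenstein series of \cite[(6.1)]{DR} to the diagonal, and replace $q$ by $q^{[M:F]}$. We obtain the elliptic modular form
\[ 2^{-d_F}L_{F,S}(\vartheta,1-\kappa)+\sum_{(\nu,\fa)}\vartheta(\fa)\N\fa^{\kappa-1}q^{{\rm Tr}_{M/\QQ}(\nu)}. \]
Here $\fa$ runs over the integral ideals of $F$ prime to $S$, and $\nu$ over the totally positive elements of $\fa$. The form has weight $\kappa d_F$ and character $n\mapsto\vartheta(n\cO_F)$. All these forms have a common level $N$ that is divisible by $p$ and prime to $t$. As $U$ and $\psi$ vary, they define a $q$-series with coefficients in $\prod_U\Lambda_U[1/p]$.

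For $n>0$, let $\cX$ be the finite $\G$-set of pairs $(\nu,\fa)$ for the field $M$ with ${\rm Tr}_{M/\QQ}(\nu)=n$. Since $M/k$ is unramified outside $S$, the set $\cX^U$ is the corresponding set of pairs for $F$. If a pair has stabilizer $H$, its ideal comes from an ideal $\fb$ of $M^H$, with Artin symbol $\sigma_\fb\in H^\ab$. Its contribution at $U\subset H$ is
\[ (\omega(\fb)\N\fb^{\kappa-1})^{[H:U]}\ver(\chi_0(\fb)^{-1}\sigma_\fb^{-1}). \]
By Lemma \ref{ring}, the coefficient of $q^n$ therefore lies in $\fB(\G)$.

The $q$-expansion principle \cite[(0.3)]{DR}, for the field $\QQ$, has the following consequence. Let $f_i$ be forms of level $N$, weight $k_i$ and character $\varepsilon_i$, with algebraic coefficients, and let $\lambda_i\in\overline\QQ_p$. If the non-constant coefficients of $\sum\lambda_if_i$ are $p$-integral, then so is $\sum\lambda_i(1-t^{k_i}\varepsilon_i(t))a_0(f_i)$.

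Now let $\lambda$ be a $\QQ_p$-linear form on $\prod_U\Lambda_U[1/p]$ with $\lambda(\fB(\G))\subset\ZZ_p$. It is a $\overline\QQ_p$-linear combination of ring homomorphisms, each given by an embedding of $O$ and a character $\psi$. So $\lambda(\Theta_\kappa)\in\ZZ_p$. As this holds for all such $\lambda$, we have $\Theta_\kappa\in\fB(\G)$.
\end{proof}

\subsection{Auxiliary primes}

Assume that $\cO_{k,S}$ is a principal ideal domain, and let $T$ be a finite set of places disjoint from $S$. Let $\alpha:G_k\to\ZZ_p$ be a surjection that defines the cyclotomic $\ZZ_p$-extension $k_\infty$. For a primitive $p^n$-th root of unity $\zeta$, put $O_n:=O[\zeta]$ and $\pi:=\zeta-1$.

\begin{proposition}\label{tw}
Fix a sufficiently large integer $m$. For all large $n$ there are a finite set $Q_n$ of primes, avoiding any given finite set, and a homomorphism $\alpha_n:G_k\to\ZZ/p^n$, unramified outside $S\cup Q_n$, such that:
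\begin{itemize}
\item[(i)] $\alpha_n\equiv\alpha\pmod{p^m}$, and $\alpha_n\equiv\alpha\pmod{p^n}$ on the decomposition groups at $S\cup T$;
\item[(ii)] if $G_k$ acts on $D:=O_n[1/p]/O_n$ through $\chi\zeta^{\alpha_n}$, then the $O_n$-length of $H^1_c(\cO_{k,S\cup Q_n},D)$ is at most $d\ord_\pi(2)+C$, with $C$ independent of $n$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $R:=(O/p)[[X]]$ and $\Psi:=\chi(1+X)^\alpha$, and set $\cW:=R(\Psi)$ and $\cW':=R(\Psi^{-1})\otimes\mu_p$. Inside $H^1(\cO_{k,S},-)$, let $\Sel$ denote the classes that are trivial at the finite places in $S$, and $\Sel'$ those that are trivial at the real places. The constants $C_i$ below are independent of $e$, $m$ and $n$.

The global and local cohomology groups of $\cW$ are finitely generated over $R$. By the long exact sequences for multiplication by $X^e$, the map $\Sel(\cW)/X^e\to\Sel(\cW/X^e)$ has kernel and cokernel of bounded length. The same holds for $\Sel'$ and $\cW'$.

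By the Greenberg--Wiles formula \cite[(8.7.9)]{NSW}, the lengths of $\Sel(\cW/X^e)$ and $\Sel'(\cW'/X^e)$ differ by a bounded amount. Indeed, $\Psi$ has infinite order on every non-archimedean decomposition group. At a real place, $H^0$ and $H^1$ of $\cW/X^e$ have the same order: both vanish if $p$ is odd, and both equal $\cW/X^e$ if $p=2$.

So $\Sel(\cW)$ and $\Sel'(\cW')$ have the same rank $s$. Choose linearly independent elements $x_1,\dots,x_s$ and $y_1,\dots,y_s$ in them. Then $X^{C_1}\Sel(\cW/X^e)$ lies in the span of the $x_i$.

\smallskip\noindent\emph{Choice of the primes.}
Put $\mathcal E:=\cO_{k,S\cup T}^\times$ and $\tilde k:=k(\chi,\mu_{p^\infty},\mathcal E^{1/p^\infty})$. The group $\Gal(\tilde k/k)$ is an extension of an abelian group by a finitely generated $\ZZ_p$-module. An equivariant homomorphism from that module to $\cW[1/X]$ or $\cW'[1/X]$ has finite Galois-stable image, and so is zero. The abelian quotient acts by a non-trivial character, so it has trivial cohomology. Hence $H^1(\tilde k/k,-)$ vanishes on both modules.

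It follows that the $x_i$, and likewise the $y_i$, restrict to linearly independent homomorphisms $G_{\tilde k}\to R$. A group is not the union of two proper subgroups. So we can successively choose $\sigma_1,\dots,\sigma_s\in G_{\tilde k}$ such that both $\det(x_i(\sigma_j))$ and $\det(y_i(\sigma_j))$ are non-zero. Let $X^{C_2}$ be divisible by both.

Put $e:=p^m$ and take $n>m$ with $2e\le\ord_\pi(p)$. Consider the finite extension of $k(\chi,\mu_{p^n},\mathcal E^{1/p^n})$ that splits $\cW/X^e$, $\cW'/X^e$ and all classes in their groups $H^1(\cO_{k,S},-)$. Choose distinct primes $q_j$ with Frobenius $\Fr_j$ equal to $\sigma_j$ on this field, and put $Q_n:=\{q_1,\dots,q_s\}$.

The group $(\cO_k/q_j)^\times/\mathcal E$ has a quotient $\ZZ/p^n$. Class field theory therefore gives $\beta_j:G_k\to\ZZ/p^n$, unramified outside $q_j$ and split at $S\cup T$, with $\beta_j(\tau_j)=1$ for a generator $\tau_j$ of tame inertia at $q_j$. Then $\alpha_n:=\alpha+p^m\sum_j\beta_j$ satisfies (i). The module $D[\pi^{2e}]$ is $R/X^{2e}$, with action through a character $\Psi_n$ for which $\Psi_n\equiv\Psi\pmod{X^e}$ and $\Psi_n(\tau_j)=1+X^e$.

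\smallskip\noindent\emph{The bound.}
Let $x\in H^1(\cO_{k,S\cup Q_n},D[\pi^{2e}])$ be trivial at the finite places in $S$, and let $\bar x$ be its reduction modulo $X^e$. Global reciprocity for $\bar x\cup y_i$ gives $\sum_j\epsilon_j\bar x(\tau_j)y_i(\sigma_j)=0$, with units $\epsilon_j$ independent of $i$. Hence $X^{C_2}\bar x(\tau_j)=0$.

The image of $\tau_j$ under $(x,\Psi_n)$ in the affine group of $R/X^{2e}$ has order dividing $p^2$. As $\N q_j\equiv1\pmod{p^2}$, it commutes with the image of $\Fr_j$. This means that
\[ X^ex(\Fr_j)=(\Psi_n(\Fr_j)-1)x(\tau_j). \]
Since $\Psi_n(\Fr_j)\equiv1\pmod{X^e}$, the element $\bar x(\Fr_j)$ is a multiple of $\bar x(\tau_j)$. So $X^{C_2}\bar x$ lies in $\Sel(\cW/X^e)$ and vanishes at each $\sigma_j$. Expressing $X^{C_1+C_2}\bar x$ in terms of the $x_i$, we find that $X^{C_1+2C_2}\bar x=0$. Therefore $X^{e+C_1+2C_2}x=0$.

Let $\mathcal S\subset H^1(\cO_{k,S\cup Q_n},D)$ consist of the classes that are trivial at the finite places in $S$. At those places $H^0(k_v,D)$ is killed by some $\pi^{C_3}$, by (i). An element of $\mathcal S[\pi^{2e}]$ lifts to a class with coefficients in $D[\pi^{2e}]$, and $\pi^{C_3}$ times the lift is a class $x$ as above. So $\mathcal S[\pi^{2e}]$ is killed by $\pi^{e+C_1+2C_2+C_3}$.

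We take $m$ so large that $e>C_1+2C_2+C_3$. Then $\mathcal S=\mathcal S[\pi^{2e}]$, and the length of this module is at most $2e(\dim H^1(\cO_{k,S},\cW/X)+s)$. Finally, there is an exact sequence
\[ {\bigoplus}_{v\in S\cup Q_n}H^0(k_v,D)\to H^1_c(\cO_{k,S\cup Q_n},D)\to\mathcal S. \]
The local term has length $\ord_\pi(2)$ at a real place, at most $C_3$ at a finite place in $S$, and at most $e$ at $q_j$. This proves (ii).
\end{proof}

\subsection{The proof of Theorem \ref{real}}

For abelian $M/k$ the theorem is \cite[Theorem 1]{DKS} for $M(\sqrt{-1})/k$. By (K1) we may therefore assume that $\Gal(M/k)=C\times P$, and fix a character $\chi_0$ of $C$. We must show that the coset of $\Det(O[P]^\times)$ defined by $\rho\mapsto u(\chi\rho)$ is trivial. By Theorem \ref{criterion} and the abelian case, it suffices to find a member of this coset whose tuple lies in $\fB(P)$.

Put $M':=M^C$. Fix $S$, $T$ and $t$ as above, with $S$ containing the places ramified in $M$, and with $T$ as in \eqref{value}. Let $\sigma_t$ be the Artin symbol of $t\cO_k$. Apply Proposition \ref{tw}, with $Q_n$ prime to $t$, and with $m$ so large that $p^m>[M'\cap k_\infty:k]$ and $p^m\nmid\alpha(\sigma_t)$.

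Put $\G:=\Gal(M'k_\infty/k)\subset P\times\ZZ_p$ and $Z:=\G\cap\ZZ_p$. Let $M_n$ be the compositum of $M'$ and the field cut out by $\alpha_n$; it is totally real. By the choice of $m$, the subgroup $\G_n:=\Gal(M_n/k)$ of $P\times\ZZ/p^n$ equals the image of $\G$.

Take $A$ and $u$ as in \eqref{value} for $L=MM_n(\sqrt{-1})$ and the sets $S\cup Q_n$ and $T$. By the abelian case, the tuple $u^{(n)}$ of $\rho\mapsto u(\chi\rho)$ lies in $\fA(\G_n)^\times$.

Let $A_\chi$ be the matrix over $O[\G_n]$ obtained from $A$ by $g\mapsto\chi(g)\bar g$. The module $H^1(C_{L,S\cup Q_n,T})$ surjects onto the free $\ZZ_p$-module on the archimedean places of $L$. So the cokernel of $A_\chi$ surjects onto $(O[\G_n]/2)^d$. As $O[\G_n]$ is local, after a change of basis $d$ columns of $A_\chi$ are divisible by $2$. Thus $\Det(A_\chi)(\rho)=2^{d\rho(1)}\Det(A')(\rho)$ for a matrix $A'$ over $O[\G_n]$.

Let $\xi$ be the tuple of $\Det(A')$, and let $\delta$ be the tuple of Euler factors at $T$. Let $\eta$ be the tuple of the factors $1-t^{d_F}\vartheta(t\cO_F)$. All three lie in $\fB(\G_n)$, by Lemmas \ref{ring} and \ref{det}. Put $b^{(n)}:=\eta\xi$. Then \eqref{value} and Proposition \ref{eis} give
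\[ b^{(n)}u^{(n)}=\delta\,\Theta_1\in\fB(\G_n). \]

Regard $O_n$ as a $\ZZ_p[\Gal(L/k)]$-algebra via $\chi\zeta^{\alpha_n}$. By the definition of $C_{L,S\cup Q_n}$, the Pontryagin dual of $O_n\otimes H^1(C_{L,S\cup Q_n})$ is the group in Proposition \ref{tw}(ii). The $T$-modification adds at most $\sum_{v\in T}\ord_\pi(\chi\zeta^{\alpha}(\Fr_v)-\N v)$ to the length. This sum is bounded, because $\alpha(\Fr_v)\ne0$.

So the value of $\xi_{\G_n}$ at the character $\zeta^{\alpha_n}$ has bounded $\pi$-adic valuation. The same holds for $\eta_{\G_n}$, because $p^m\nmid\alpha_n(\sigma_t)$. Hence the image of $b^{(n)}_{\G_n}$ in $(O/p)[\ZZ/p^n]=R/X^{p^n}$ has bounded $X$-adic order.

We keep only the components at subgroups containing the image of $Z$, and pass to a subsequence along which $b^{(n)}$ and $u^{(n)}$ converge at every finite level. The limits $b$ and $x$ satisfy the hypotheses of Lemma \ref{cancel}, so $x\in\fB(\G,Z)$. The image of $x$ in $\fB(P)$ is a limit of tuples from the coset under consideration. That coset is compact, so the proof is complete. \qed

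\section{A local-global principle}\label{lg}

\subsection{Statement of the principle}

Throughout this section $\cT$ is a family such that $\cT_{L/k}=0$ whenever $L/k$ is abelian or $L$ is totally real.

\begin{theorem}\label{principle}
Let $L/k$ be a finite Galois extension with group $G$.
\begin{itemize}
\item[(i)] Suppose that $G$ is a $p$-group. Then $\cT_{L/k}$ has a unique representative $w$ of finite order that is trivial on linear characters. For each subgroup $U$ there are $\varepsilon_U\in\mu_p$ and $\gamma_U\in U^\ab$ such that $w(\Ind_U^G\psi)=\varepsilon_U\psi(\gamma_U)$ for all linear $\psi$. Moreover $\gamma_U^p=1$, and $\gamma_U$ has trivial image in $G^\ab$.
\item[(ii)] In general, $p\cT_{L/k}=0$ and $\cT_{L/k}=e_G\cT_{L/k}$.
\end{itemize}
\end{theorem}

\subsection{The integral logarithm}

Let $u$ represent $\cT_{L/k}$, and extend $\log u$ linearly to class functions. For a $\ZZ_p$-valued class function $f$, put $f^{(p)}(g):=f(g^p)$ and
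\[ \Gamma_k(f):=(\log u)(f-p^{-1}f^{(p)})\in\QQ_p/\ZZ_p. \]
This is independent of $u$, because the logarithm of Oliver and Taylor is integral on units \cite[Theorem 6.2]{Ol}. So $\Gamma_k$ is a linear form on locally constant class functions $G_k\to\ZZ_p$. It kills those that factor through an abelian or a totally real extension.

For a finite extension $k'/k$ one has
\begin{equation}\label{indf}
\Gamma_{k'}(f)=\Gamma_k(\Ind'f),\qquad(\Ind'f)(g):=\sum f(x^{-1}g^mx).
\end{equation}
The sum is over the orbits $\langle g\rangle xG_{k'}$ in $G_k/G_{k'}$ whose length $m$ is a power of $p$. Indeed, an orbit of length $m=p^i>1$ splits into $p$ orbits under $g^p$. This shows that $\Ind'f-p^{-1}(\Ind'f)^{(p)}=\Ind(f-p^{-1}f^{(p)})$.

Note that $\Ind'f=\Ind f$ if every element of $G_k$ that has a power in the support of $f$ lies in $G_{k'}$.

\subsection{Divisible extensions}

Call a finite Galois extension $K/k$ \emph{$N$-divisible} if, for each intermediate field $F$, every linear character of $\Gal(K/F)$ is the $N$-th power of a character of $G_F$. This property passes to subquotients.

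\begin{lemma}\label{gw}
For each $n$ there is a number field $E_n$ with the following property. Suppose that $[K:\QQ]\le n$, that all places above $2\infty$ split completely in $K/k$, and that every place ramified in $K/k$ lies above a prime that splits completely in $E_n$. Then $K/k$ is $n!$-divisible.
\end{lemma}

\begin{proof}
Put $N:=n!$. Let $E_n$ be generated by $\mu_{N^2}$ and the $N$-th roots of $1+\zeta$, for all roots of unity $\zeta$ of order at most $4n$. By class field theory it suffices to show that a character $\psi$ of $\Gal(K/F)$ kills every idele $x$ with $x^N\in F^\times$.

By the Grunwald--Wang theorem \cite[Ch.~X, \S1]{AT}, we may change $x$ by an element of $F^\times$ so that $x^N$ is $1$ or $(1+\zeta)^N$. Here $\zeta\neq-1$ has $2$-power order and $\zeta+\zeta^{-1}\in F$. At places above $2\infty$ the character $\psi_v$ is trivial. At the other unramified places $x_v$ is a unit. At ramified places $x_v$ is an $N$-th power. So $\psi(x)=1$.
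\end{proof}

\begin{proposition}\label{flat}
If $K/k$ has degree $n$ and is $n!$-divisible, then $\Gamma_k$ kills all class functions on $\Delta:=\Gal(K/k)$.
\end{proposition}

\begin{proof}
Call a class function $f$ on $G_k$ \emph{$(K,N)$-flat} if $f(g)=f(g')$ whenever $g$ and $g'$ have the same image $\delta\in\Delta$ and $g^N=g'^N$ in $G_{K^\delta}^\ab$. We prove by induction on $n$ that $\Gamma_k$ kills all $(K,n!)$-flat functions. For $n=1$ these factor through $G_k^\ab$. Let $n>1$ and put $N:=(n-1)!$.

\smallskip
(a) Let $f$ be $(K,N)$-flat and supported above the conjugacy class of some $\delta\ne1$. Let $k'$ be the fixed field of the centralizer of $\delta$, and let $f_\delta$ be the part of $f$ supported above $\delta$. Then $\Gamma_k(f)=\Gamma_{k'}(f_\delta)$ by \eqref{indf}. By divisibility, the map $G_{K^\delta}^\ab\to\langle\delta\rangle$ kills $N$-torsion. So $f_\delta$ is $(K^\delta,N)$-flat over $k'$. Since $[K^\delta:k']<n$, induction gives $\Gamma_k(f)=0$.

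\smallskip
(b) Let $f$ be $(K,N)$-flat and supported on $G_K$. It is then a $\Delta$-invariant function on $\mathcal A:=G_K^\ab/G_K^\ab[N]$. Suppose that it vanishes on $\mathcal A^\Delta$. By compactness, $f$ factors through a finite quotient of the $\Delta$-module $\mathcal A$ in which no point of its support is fixed.

So $f$ is a combination of indicator functions of non-trivial orbits. Each of these is $\Ind'$ of the indicator function of one point, taken from the fixed field $k'$ of its stabilizer. The latter function is $(K,N)$-flat and $[K:k']<n$. So again $\Gamma_k(f)=0$.

\smallskip
(c) Let $f$ be $(K,nN)$-flat. Choose a locally constant function $\phi$ on $G_K^\ab$ with $f(g)=\phi(g^{nN})$ for $g\in G_K$. For $g\in G_k$ put $f'(g):=\phi(\ver(g)^N)$. This function factors through $G_k^\ab$ and is $(K,N)$-flat.

If $g\in G_K$ maps into $\mathcal A^\Delta$, then $\ver(g)^N=\prod_{\sigma\in\Delta}\sigma(g^N)=g^{nN}$, so $f'(g)=f(g)$. Thus $f-f'$ is a sum of functions of types (a) and (b), and $\Gamma_k(f)=\Gamma_k(f')=0$.
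\end{proof}

\subsection{Auxiliary fields}

Fix a finite set $S\ni\infty$ of places of $\QQ$ and a number field $E$. Call a finite Galois extension of $\QQ$ \emph{admissible} if every prime outside $S$ that ramifies in it splits completely in $E$.

Let $L\subset L'$ be finite Galois extensions of $\QQ$ with groups $G$ and $G'$. For $\ell\in S$ let $D_\ell\subset G$ and $D'_\ell\subset G'$ be the images of $G_\ell$. We say that $L'$ \emph{separates} $L$ if the following hold for all $\ell,\ell'\in S$.
\begin{itemize}
\item The map $D'_\ell\to D_\ell$ is bijective.
\item If $g\in G'$ conjugates a non-trivial element of $D'_\ell$ into $D'_{\ell'}$, then $\ell=\ell'$ and the image of $g$ in $G$ lies in $D_\ell$.
\end{itemize}

\begin{lemma}\label{fields}\
\begin{itemize}
\item[(i)] For each finite Galois extension $L_0/\QQ$ there is a totally real admissible field $M$ such that $G_\ell\cap G_M\subset G_{L_0}$ for all finite $\ell\in S$.
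\item[(ii)] Every admissible field $L$ is separated by an admissible field $L'$, which is totally real if $L$ is.
\end{itemize}
The degrees of $M$ and $L'$ are bounded in terms of $\#S$ and the degree of $L_0$, respectively $L$. In particular, the bounds do not depend on $E$.
\end{lemma}

\begin{proof}
We start with a general construction. Let $L$ be admissible with group $G$. Let $V_0$ be a finite $G$-module, and let $x_\ell\in H^1(\QQ_\ell,V_0)$ be given for $\ell\in S$. Let $r$ be the least odd prime not dividing $\#V_0$, and let $E'$ be the Galois closure of $EL(\mu_{\#V_0})$.

Choose a prime $q\notin S$ that splits completely in $E'(\mu_r,\ell^{1/r}:\ell\in S\setminus\{\infty\})$. Let $\theta:G_\QQ\to\mu_r$ have order $r$ and conductor $q$. Then $\theta$ is trivial on $G_\ell$ for $\ell\in S$. Let $G_\QQ$ act on $V:=V_0\otimes\ZZ[\zeta_r]$ through $G\times\mu_r$, and let $V^*$ be the Cartier dual of $V$.

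The central subgroup $\mu_r$ of $\Gal(E'(\theta)/\QQ)$ has no non-zero fixed points on $V^*$, so $H^1(E'(\theta)/\QQ,V^*)=0$. Let $S_1$ consist of $S$, $q$, the primes ramified in $L$ and those dividing $\#V_0$. By the Chebotarev density theorem, there is a finite set $Q$ of primes outside $S_1$, completely split in $E'(\theta)$, such that localization at $Q$ is injective on $H^1(\ZZ[1/S_1],V^*)$.

Poitou--Tate duality \cite[(8.6.10)]{NSW} now gives a class $x\in H^1(\QQ,V)$ that is unramified outside $S_1\cup Q$, equals $x_\ell\otimes1$ at $\ell\in S$, and is trivial at $S_1\setminus S$. The resulting homomorphism $G_\QQ\to V\rtimes(G\times\mu_r)$ cuts out an admissible field. This field is totally real if $L$ is totally real and $x_\infty=0$.

(i) Put $n:=[L_0:\QQ]$. Each completion of $L_0$ is reached from $\QQ_\ell$ by a tower of cyclic extensions of degree dividing $n$. We start from $L=\QQ$ and realize these steps one at a time. For this we apply the construction with $V_0=(\ZZ/n)[G]$. By Shapiro's lemma, $H^1(\QQ_\ell,V_0)$ contains all $\ZZ/n$-valued characters of the completion of $L$ at $\ell$.

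(ii) Put $n:=\#G$ and
\[ V_0:={\bigoplus}_{\ell\in S}\ker\bigl((\ZZ/n)[G]\to(\ZZ/n)[G/D_\ell]\bigr). \]
Let $x_\ell$ be the cocycle $d\mapsto d-1$ of $D_\ell$, with values in the $\ell$-th summand. Up to conjugation by $V$, we then have $D'_\ell=\{(x_\ell(d),d):d\in D_\ell\}$.

Suppose that $(v,g,\zeta)$ conjugates $(x_\ell(d),d)$ to $(x_{\ell'}(h),h)$, where $d\ne1$. Then $h=gdg^{-1}$, and the $\ell$-th components give
\[ (h-1)(\zeta g-\delta_{\ell\ell'}-v_\ell)=0, \]
where $\delta_{\ell\ell'}$ is the Kronecker symbol. The group $\langle h\rangle$ acts freely on $gD_\ell$. So the sum over $gD_\ell$ of the coefficients of $\zeta g-\delta_{\ell\ell'}-v_\ell$ is divisible by the order of $h$. This sum is the unit $\zeta$ unless $\ell=\ell'$ and $g\in D_\ell$.
\end{proof}

\subsection{The proof of Theorem \ref{principle}}

Fix a finite Galois extension $L_0/\QQ$ containing $\sqrt{-1}$. Let $S$ consist of $2$, $\infty$ and the primes ramified in $L_0$. By Lemma \ref{fields} we choose admissible fields
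\[ M_0\subset M_1\subset L:=L_0M_1\subset L'\subset L''. \]
Here $M_0$ is as in (i) of that lemma, $M_1$ is totally real and separates $M_0$, $L'$ separates $L$, and $L''$ separates $L'$. Write $G^+$, $G$, $G'$ and $G''$ for the Galois groups of $M_1$, $L$, $L'$ and $L''$ over $\QQ$. For finite $\ell\in S$, the images of $G_\ell$ in all five Galois groups are isomorphic.

The degree of $L''$ is at most an integer $n\ge p$ that is independent of $E$, so we may take $E=E_n$. Lemma \ref{gw} then gives the following.
\begin{itemize}
\item[($\dagger$)] Every Galois extension $K/k$ inside $L''$ in which all places above $S$ split completely is $n!$-divisible.
\end{itemize}

\subsubsection{Vanishing of the logarithm}
We show that $\Gamma_k=0$ for all $k$. By \eqref{indf}, and since $L_0$ is arbitrary, it suffices to show that $\Gamma_\QQ$ kills each class function $f$ on $\Gal(L_0/\QQ)$. After subtracting a function on $\Gal(\QQ(\sqrt{-1})/\QQ)$, we may assume that $f$ vanishes on $G_\infty$.

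Since $M_1$ separates $M_0$, there is a class function $f^+$ on $G^+$ that agrees with $f$ on $G_\ell$ for every $\ell\in S$. As $M_1$ is totally real, $\Gamma_\QQ(f^+)=0$.

Let $g\in G'$ lie in the support of $f-f^+$, and let $H$ be its centralizer. The image of $g$ in $G$ lies in no conjugate of any $D_\ell$. So $H$ meets every conjugate of every $D'_\ell$ trivially. By ($\dagger$) and Proposition \ref{flat}, $\Gamma_{L'^H}$ kills the indicator function of $g$ in $H$. By \eqref{indf}, $\Gamma_\QQ$ then kills the indicator function of the class of $g$ in $G'$. Hence $\Gamma_\QQ(f-f^+)=0$.

\subsubsection{Elementary groups}
Consider any extension $K/k$ with $p$-elementary group $C\times P$, and a component $u_\chi$ as in (K1). Put $O:=\ZZ_p[\chi]$. By the abelian case we may assume that $u_\chi$ is trivial on linear characters.

Write $\log u_\chi(\rho)=\rho(\lambda)$, with $\lambda$ a linear combination of conjugacy classes of $P$. Let $\Phi$ be the $\varphi$-semilinear map given by $[g]\mapsto[g^p]$. Since $\Gamma_k=0$, the element $(1-p^{-1}\Phi)\lambda$ has coefficients in $O$. Its image in $O[P^\ab]$ is zero, so by \cite[Theorem 6.6]{Ol} it is the integral logarithm of a unit of $O[P]$.

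The operator $1-p^{-1}\Phi$ is injective. Hence $u_\chi$ is congruent modulo $\Det(O[P]^\times)$ to a function $w$ of finite order. By the abelian case and (K2), one has $w_U=\varepsilon_U\gamma_U$ with $\varepsilon_U\in\mu(O)$ and $\gamma_U\in U^\ab$. We may normalize $w$ so that $w_P=1$, and it is then unique by (K2).

Let $V\subset U$ have index $p$. For a linear character $\psi$ of $U$ one has $\Ind_V^U(\psi|_V)=\sum_\theta\psi\theta$, where $\theta$ runs over the characters of $U/V$. It follows that
\begin{equation}\label{eps}
\varepsilon_V=\varepsilon_U^p\,{\prod}_\theta\,\theta(\gamma_U),
\end{equation}
and that $\gamma_V$ maps to $\gamma_U^p$ in $U^\ab$. Since $\gamma_V$ is fixed by $U$, applying the transfer gives $\gamma_V^p=\ver(\gamma_U^p)$. By induction on the index, $\gamma_V^p=1$, the image of $\gamma_V$ in $P^\ab$ is trivial, and $\varepsilon_V^p=1$. This proves (i). It also shows that $w^p=1$, so $p\cT=0$ by (K1).

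Suppose now that $K/k$ is $p$-divisible. Choose a Galois $p$-extension of $k$ with group $\hat P\to P$ such that each linear character of each $U\subset P$ is a $p$-th power on the inverse image $\hat U$. Such characters kill $\gamma_{\hat U}$, and \eqref{eps} then gives $\varepsilon_{\hat U}=1$ by induction. So the function $w$ for $\hat P$ is trivial on $R(P)$. Thus
\begin{equation}\label{divzero}
\cT_{K/k}=0\quad\text{if $K/k$ is $p$-elementary and $p$-divisible.}
\end{equation}

\subsubsection{Reduction to $p$-subgroups}
It remains to show that $(1-e_G)\cT_{L/\QQ}=0$, since this property passes to subquotients.

For $\ell\in S$ let $H_\ell\subset G'$ be the inverse image of $D_\ell$. Let $h_\ell$ be the indicator function of those elements of $H_\ell$ whose $p$-regular part is conjugate in $H_\ell$ to a non-trivial element of $D'_\ell$. On the $p$-torsion of $\cK^0(G')$ define
\[ r_\ell(x):=\defl(h_\ell\res_{H_\ell}x)\in\cK^0(D_\ell). \]
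This map is dual to $\rho\mapsto\Ind_{H_\ell}^{G'}(h_\ell\rho)$. By separation, the latter function takes the value $\rho(\bar g)$ at $g$ if the $p$-regular part of $g$ lies in $D'_\ell\setminus\{1\}$. It vanishes outside the conjugates of such elements.

Put $h:=\sum_\ell\Ind_{H_\ell}^{G'}h_\ell$. This is the indicator function of the elements of $G'$ whose $p$-regular part is non-trivial and conjugate into some $D'_\ell$. Comparing characters, we find that $e_{D_\ell}r_\ell=0$ and that
\begin{equation}\label{local}
\defl_G(hx)={\sum}_\ell\ind_{D_\ell}^Gr_\ell(x),\qquad r_\ell(\ind_{D'_{\ell'}}^{G'}y)=\delta_{\ell\ell'}(1-e_{D_\ell})y.
\end{equation}

Put $e:=1-e_{G'}-h$, and inflate it to $G''$. Let $H\subset G''$ be a $p$-elementary subgroup on which $e$ is not identically zero. Then $H$ has a central element whose image in $G'$ is not conjugate into any $D'_\ell$. Since $L''$ separates $L'$, all places above $S$ split completely in $L''/L''^H$. So $\res_H\cT_{L''/\QQ}=0$, by ($\dagger$) and \eqref{divzero}.

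By (K1) it follows that $e\cT_{L''/\QQ}=0$, and hence that $(1-e_{G'})\cT_{L'/\QQ}=h\cT_{L'/\QQ}$. We multiply by the inflation of $1-e_G$ and deflate to $G$. By \eqref{local} this gives
\[ (1-e_G)\cT_{L/\QQ}={\sum}_\ell\ind_{D_\ell}^Gy_\ell,\qquad y_\ell:=r_\ell(\cT_{L'/\QQ}). \]

Here $y_\infty=0$, because $D_\infty$ is abelian. Now deflate to $G^+$ and multiply by $1-e_{G^+}$. Since $\cT_{M_1/\QQ}=0$, we obtain $\sum_{\ell\neq\infty}\ind_{D_\ell}^{G^+}y_\ell=0$. The second formula in \eqref{local} holds equally for the pair $M_0\subset M_1$, and it shows that every $y_\ell$ vanishes. \qed

\section{Self-dual characters and the proof of the main result}\label{signs}

\subsection{A computation of signs}

Let $p=2$, and let $\cT$ be as in \S\ref{lg}. For a number field $F$, the representatives in Theorem \ref{principle}(i) are compatible, by uniqueness. They define a $\{\pm1\}$-valued homomorphism $w_F$ on the virtual characters of the maximal pro-$2$ quotient of $G_F$. If $F$ lies in a Galois $2$-extension of $k$, then (K2) shows that
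\begin{equation}\label{basechange}
w_k(\Ind\rho)=w_F(\rho)\quad\text{if $\rho$ has even degree and trivial determinant.}
\end{equation}

For a character $\psi$ of $G_F$ of $2$-power order, let $\beta(\psi)\in H^2(F,\ZZ/2)=\Br(F)[2]$ be its Bockstein. The kernel of $\beta$ consists of the squares. The map $\beta$ is surjective, since $H^2(F,\QQ_2/\ZZ_2)=0$ by a theorem of Tate \cite[\S6]{Se}. For $a\in F^\times/F^{\times2}$, let $\theta_a$ be the associated quadratic character. In terms of quaternion algebras, $\beta(\theta_a)=(a,a)=(a,-1)$.

Let $K=F(\sqrt a)$ with $a\ne1$. Since $w_F(1+\theta_a)=1$, Theorem \ref{principle}(i) shows that $\psi\mapsto w_F(\Ind\psi)$ is a homomorphism on the characters of $G_K$ of $2$-power order. It kills squares and restrictions from $G_F$. The sequence
\[ H^2(F,\ZZ/2)\xrightarrow{\rm res}H^2(K,\ZZ/2)\xrightarrow{\rm cor}H^2(F,\ZZ/2) \]
is exact. So there is a homomorphism $\delta_a$ from the image of ${\rm cor}$ to $\{\pm1\}$ such that
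\begin{equation}\label{delta}
w_F(\Ind\psi)=\delta_a(\beta(\psi\circ\ver)).
\end{equation}
We recall that $\psi\circ\ver=\theta_a\det(\Ind\psi)$.

\begin{lemma}\label{symbol}
Put $B(a,b):=\delta_a((-a,b))$ for $a\ne1$, and $B(1,b):=1$. Then $B$ is well defined, symmetric and bimultiplicative, and $B(-1,b)=1$. Moreover, $B(a,b)$ depends only on the class $(a,b)\in\Br(F)$.
\end{lemma}

\begin{proof}
If $a\neq1$ and $b\in\{1,a\}$, then $(-a,b)=0$. So $B$ is trivial on dependent pairs.

Suppose that $a$ and $b$ are independent, and let $Q_8$ be the quaternion group. By the theorem of Tate just quoted, the surjection $(\theta_a,\theta_b):G_F\to Q_8/\{\pm1\}$ lifts to a representation $\rho:G_F\to Q_8\cdot\mu_{2^\infty}\subset{\rm GL}_2(\CC)$. The class $\beta(\det\rho)$ is the obstruction to lifting to $Q_8$, which is $(a,a)+(a,b)+(b,b)$.

The representation $\rho$ is induced from a character $\psi$ of $F(\sqrt a)$, and
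\[ \beta(\psi\circ\ver)=(a,b)+(b,b)=(-a,b). \]
So $B(a,b)$ is defined and equals $w_F(\rho)$. The same holds for $B(b,a)$. Thus $B$ is symmetric. It is multiplicative in $b$ by definition, and hence in both variables.

Clearly $B(-1,b)=1$. Hence $B(a,b)=B(-a,b)$, and this equals $1$ whenever $(a,b)=0$. In particular $B$ is a Steinberg symbol. It therefore factors through $K_2(F)/2$, which is isomorphic to $\Br(F)[2]$ by \cite{Ta}.
\end{proof}

\begin{proposition}\label{selfdual}
Let $L/k$ be a finite Galois $2$-extension with group $P$. Then $w_k(\rho)=1$ for every orthogonal character $\rho$ of $P$. If $(*)$ holds, the same is true for every symplectic character.
\end{proposition}

\begin{proof}
By Galois equivariance $w_k(\rho+\bar\rho)=1$, so we may assume that $\rho$ is irreducible. Then $\rho$ is induced from a character $\rho'$ of a subgroup $U$, of the same type and of degree at most $2$ \cite[Ch.~III]{Ma}. Put $F:=L^U$.

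Let $\rho'$ be any orthogonal character of degree $2$ of $U$. If it is reducible, then $w_F(\rho')=1$. If it is irreducible, then it is dihedral, so $\rho'=\Ind\psi$ with $\psi\circ\ver=1$, and $w_F(\rho')=1$ by \eqref{delta}. In both cases \eqref{basechange} gives
\[ w_k(\Ind\rho')=w_k(\Ind(1+\det\rho')). \]
This reduces the orthogonal case to real linear characters of subgroups $V$. If $V\ne P$, choose $U\supset V$ with $[U:V]=2$. Inducing to $U$ and using the last formula reduces us to real linear characters of $U$. We thus arrive at linear characters of $P$, on which $w_k$ is trivial.

Now let $\rho'$ be irreducible and symplectic of degree $2$. Its image is a generalized quaternion group, and $\rho'=\Ind\psi$ for a character $\psi$ of a field $F(\sqrt a)\subset L$. Complex conjugations act through the centre, so $a$ is totally positive. By \eqref{basechange} and \eqref{delta}, we have $w_k(\rho)=\delta_a((a,-1))$.

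Let $v$ be a place of $F$ at which $-a$ is a square. Then $v$ is not real. By $(*)$, it is not a $2$-adic place of odd degree. Hence $(a,-1)_v=(-1,-1)_v=0$. So $F(\sqrt{-a})$ splits $(a,-1)$, and $(a,-1)=(-a,b)$ for some $b$. By Lemma \ref{symbol},
\[ w_k(\rho)=B(a,b)=B(-a,b)=B(a,-1)=1. \qedhere \]
\end{proof}

\subsection{The proof of Theorem \ref{main}}

By (Ab$_p$) and Theorem \ref{real}, the results of \S\ref{lg} apply to $\cT:=T\Omega^\omega$. For a $p$-subgroup $P$ of $G$, let $w_P$ be the representative of $\cT_{L/L^P}$ given by Theorem \ref{principle}(i). By Theorem \ref{principle}(ii) and (K3), there are integers $n_P$ such that $\cT_{L/k}$ is represented by
\begin{equation}\label{w}
w(\rho):={\prod}_Pw_P(\rho|_P)^{n_P}.
\end{equation}
Each $w_P$ takes values in $\mu_p$. It is $\Gal(\overline\QQ/\QQ)$-equivariant, because $\QQ(\mu_{p^\infty})/\QQ$ is totally ramified at $p$.

Property (i) is clear. For odd $p$, equivariance shows that $w$ is trivial on real-valued characters. For $p=2$, properties (ii) and (iii) follow from Proposition \ref{selfdual}, since $(*)$ passes from $L/k$ to $L/L^P$.

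Suppose that $\sqrt{-1}\in L$. Since $\gamma_U$ has trivial image in $P^\ab$, each $w_P$ is invariant under twisting by linear characters. So $w(\omega\rho)=w(\rho)$, and $T\Omega_p(L/k)=\cT_{L/k}$. By deflation this equality holds for all $L/k$. In particular $w$ represents $T\Omega_p(L/k)$.

Finally, let $L$ be totally real or CM. By functoriality we may assume that $k=\QQ$ and $\sqrt{-1}\in L$. Then $G=G^+\times\langle c\rangle$, with $G^+=\ker\omega$. By Theorem \ref{real}, $w$ agrees on $R(G/\langle c\rangle)$ with $\Det(x)$ for some $x\in\ZZ_p[G^+]^\times$. Both functions are invariant under twisting by $\omega$, so $w=\Det(x)$. \qed

\subsection{The proof of Corollary \ref{cor}}

By Brauer induction, $T\Omega(L/k)$ lies in $K_0(\ZZ[G],\QQ[G])=\bigoplus_pK_0(\ZZ_p[G],\QQ_p[G])$. Let $w^{(p)}$ be the function \eqref{w} for the prime $p$; it is trivial if $p\nmid\#G$. Claims (ii) and (iii) now follow from Theorem \ref{main}.

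For $\ell\ne p$ and a $p$-group $P$, the order $\ZZ_\ell[P]$ is maximal. So \eqref{w} shows that $w^{(p)}\in\Det(\ZZ_\ell[G]^\times)$. Hence $w:=\prod_pw^{(p)}$, which is a unit of the centre of $\QQ[G]$, represents $T\Omega(L/k)$ at every prime.

Under either hypothesis of (i), $w$ is positive on all irreducible symplectic characters. By the Hasse--Schilling--Maass theorem it is then the reduced norm of an element of $K_1(\QQ[G])$. So $T\Omega(L/k)$ has zero image in $K_0(\ZZ[G])$, which means that $\Omega(L/k,3)=W_{L/k}$. In general the same argument applies to $w^2$, and gives $2\,\Omega(L/k,3)=2W_{L/k}=0$. \qed

\begin{thebibliography}{99}

\bibitem{AT} E. Artin, J. Tate, \emph{Class field theory}, Benjamin, 1968.

\bibitem{BrBu} M. Breuning, D. Burns, Leading terms of Artin $L$-functions at $s=0$ and $s=1$, Compos. Math. \textbf{143} (2007), 1427--1464.

\bibitem{BB} D. Bullach, D. Burns, On Euler systems and Nekov\'a\v r--Selmer complexes, arXiv:2509.13894.

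\bibitem{BBDS} D. Bullach, D. Burns, A. Daoud, S. Seo, Dirichlet $L$-series at $s=0$ and the scarcity of Euler systems, arXiv:2111.14689.

\bibitem{Bu} D. Burns, On derivatives of $p$-adic $L$-series at $s=0$, J. reine angew. Math. \textbf{762} (2020), 53--104.

\bibitem{BKS} D. Burns, M. Kurihara, T. Sano, Iwasawa theory and zeta elements for $\GG_m$, arXiv:1506.07935.

\bibitem{BS} D. Burns, T. Sano, On non-commutative Iwasawa theory and derivatives of Euler systems, arXiv:2211.00276.

\bibitem{Ch} T. Chinburg, Exact sequences and Galois module structure, Ann. of Math. \textbf{121} (1985), 351--376.

\bibitem{DKS} S. Dasgupta, M. Kakde, J. Silliman, On the minus part of the equivariant Tamagawa number conjecture for an abelian CM extension of a totally real field, arXiv:2312.09849.

\bibitem{DR} P. Deligne, K. Ribet, Values of abelian $L$-functions at negative integers over totally real fields, Invent. Math. \textbf{59} (1980), 227--286.

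\bibitem{Dr} A. Dress, A characterisation of solvable groups, Math. Z. \textbf{110} (1969), 213--217.

\bibitem{GRW} K. W. Gruenberg, J. Ritter, A. Weiss, A local approach to Chinburg's root number conjecture, Proc. London Math. Soc. \textbf{79} (1999), 47--80.

\bibitem{Ka} M. Kakde, The main conjecture of Iwasawa theory for totally real fields, Invent. Math. \textbf{193} (2013), 539--626.

\bibitem{Ma} J. Martinet, Character theory and Artin $L$-functions, in \emph{Algebraic number fields} (Durham, 1975), Academic Press, 1977, 1--87.

\bibitem{NSW} J. Neukirch, A. Schmidt, K. Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.

\bibitem{Ol} R. Oliver, \emph{Whitehead groups of finite groups}, London Math. Soc. Lecture Note Ser. 132, Cambridge Univ. Press, 1988.

\bibitem{RW1} J. Ritter, A. Weiss, Congruences between abelian pseudomeasures, II, arXiv:1001.2091.

\bibitem{RW2} J. Ritter, A. Weiss, On the `main conjecture' of equivariant Iwasawa theory, J. Amer. Math. Soc. \textbf{24} (2011), 1015--1050.

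\bibitem{Se} J.-P. Serre, Modular forms of weight one and Galois representations, in \emph{Algebraic number fields} (Durham, 1975), Academic Press, 1977, 193--268.

\bibitem{Ta} J. Tate, Relations between $K_2$ and Galois cohomology, Invent. Math. \textbf{36} (1976), 257--274.

\bibitem{Wi} A. Wiles, On a conjecture of Brumer, Ann. of Math. \textbf{131} (1990), 555--565.

\end{thebibliography}

\end{document}
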